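\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\def\F{{\mathbb F}}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\V{{\mathcal V}}
\def\Ev{{\mathcal E}}
\def\Sym{{\bf Sym}}
\def\QSym{{\it QSym}}
\def\Sol{{\rm Sol}}
\def\Hom{{\rm Hom}}
\def\agr{{\rm agr}}
\def\eps{\varepsilon}
\def\<{\langle}
\def\>{\rangle}

\title{Capacity-achieving foldable codes with tree parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that random foldable codes of length $n$, built on a random base code
of constant length, come within any $\eps>0$ of the generalized Singleton bound
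for list decoding, over fields of size $O(\log n)$. This order of magnitude is
optimal. Over fields of size at least $n$, they also have mutual correlated
agreement up to capacity, so that the folding proximity test has the best
possible soundness per query, up to $\eps$. The proofs rest on the block
factorization of the Kostka matrices of Lascoux, Novelli and Thibon.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A linear code is foldable if it arises from a short code by repeatedly turning
two codewords $l,r$ into $(l+yr,\,l+y'r)$, where $y,y'$ are vectors of
parameters. Such codes are encoded in time $O(n\log n)$, and they admit the
proximity test FRI \cite{FRI,ZCF} on which many cryptographic proof systems are
built. The cost of this test depends on the radius up to which the code has
small lists and correlated agreement. For a code of rate $R$, the natural limit
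is the capacity $1-R$.

For Reed--Solomon codes on smooth subgroups, the classical foldable codes,
correlated agreement was proved up to the Johnson radius $1-\sqrt R$ in
\cite{BCIKS} and conjectured up to capacity \cite{BCIKS,WHIR}. The strongest
forms of these conjectures are false \cite{BCHKS,CS}. Optimal lists at capacity
are known for Reed--Solomon codes on random points \cite{BGM,GZ,AGL} and for
folded Reed--Solomon codes \cite{CZ}, and Goyal and Guruswami \cite{GG} obtained
correlated agreement for both. But random points do not fold, and the second
family packs many field elements into each symbol.

Zeilberger, Chen and Fisch \cite{ZCF} proposed to draw the parameters $y,y'$ at
random. Their bound on the distance falls short of $1-R$ by a term of order
$\log n/\log q$, so it needs a field of size $q$ polynomial in $n$. For lists
and correlated agreement, the only results on these codes known to us are those
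valid for all codes of a given distance, such as \cite{Zei}, and they do not
pass the Johnson radius. This leaves two questions. Do random foldable codes
reach capacity, and how large must the field be?

We answer both. Over fields of size $O(\log n)$, random foldable codes come
within $\eps$ of the Singleton bound (Theorem~\ref{thm-dist}) and, for a random
base code of constant length, of the generalized Singleton bound for each list
size (Theorem~\ref{thm-list}). No foldable code with a base of bounded length
can do so over a field of size $o(\log n)$ (Proposition~\ref{prop-low}). In the
last section we obtain mutual correlated agreement at radius $1-R-\eps$, with
error $21n/(\eps^2q)$. A word far from the code then survives one query of the
folding test with probability at most $R+\eps$, where the Johnson radius would
give $\sqrt R$.

The idea comes from work of Lascoux, Novelli and Thibon on noncommutative
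Macdonald polynomials \cite{LNT}. They noticed that one may put an independent
parameter on each node of a binary tree, and that the determinant of the
resulting Kostka matrix still factors block by block. A foldable code is a stack
of such matrices. Since the nodes are independent, one level of the code has
exponentially many specializations which split it into two copies of the
previous level. Averaging over all of them keeps the losses from piling up along
the $\log n$ levels.

Our results are asymptotic, and the constants are too large for practical use.
We give no decoding algorithm, and we prove nothing about Reed--Solomon codes on
subgroups, whose parameters are not independent.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notations}

We write $\F$ for the field with $q$ elements, $[n]=\{1,\dots,n\}$ and
$x_+=\max(x,0)$.

A \emph{code} is a family $G=(g_j)_{j\in N}$ of linear forms on a vector space
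$M\ne0$ over $\F$. The elements of $M$ are the \emph{messages}, the vectors
$G(m)=(g_j(m))_{j\in N}$ are the \emph{codewords}, and $C(G)\subseteq\F^N$ is
the space of codewords. The length is $n=|N|$, and the rate is $R=k/n$, where
$k=\dim M\le n$.

The \emph{relative distance} $\delta(G)$ is the least proportion of nonzero
coordinates in $G(m)$, for $m\neq0$. The code is \emph{MDS} if any $k$ of the
forms $g_j$ are independent. The number of coordinates at which two words
$f,f'$ coincide is $\agr(f,f')$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Foldable codes as stacks of Kostka matrices}

\subsection{Factorized elements}

In \cite{LNT}, the space $\Sym_{d+1}$ of noncommutative symmetric functions of
degree $d+1$ and its dual $\QSym_{d+1}$ are identified with Grassmann algebras
on $\eta_1,\dots,\eta_d$ and $\xi_1,\dots,\xi_d$, the increasing monomials being
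dual bases. We only use the vector space structure, with coefficients in $\F$.
The factorized elements
\begin{equation}
K(Y)=(1+y_1\eta_1)\cdots(1+y_d\eta_d),\qquad
K^*(X)=(x_1-\xi_1)\cdots(x_d-\xi_d)
\end{equation}
satisfy
\begin{equation}\label{pairing}
\<K^*(X),K(Y)\>=\prod_{i=1}^d(x_i-y_i).
\end{equation}

Attach a parameter $y_u$ to each nonempty binary word $u$ of length at most $d$,
and let $Y_u=(y_{u_1},y_{u_1u_2},\dots,y_u)$. The \emph{Kostka matrix} has as
rows the coordinates of the $K(Y_u)$, for $u\in\{0,1\}^d$. For example, with
$d=2$, it is
\begin{equation}
\begin{pmatrix}
1&y_{00}&y_0&y_0y_{00}\\
1&y_{01}&y_0&y_0y_{01}\\
1&y_{10}&y_1&y_1y_{10}\\
1&y_{11}&y_1&y_1y_{11}
\end{pmatrix}.
\end{equation}
For square blocks $A,B$ of order $m$, one has
\begin{equation}\label{block}
\begin{vmatrix}A&\alpha A\\ B&\beta B\end{vmatrix}
=(\beta-\alpha)^m\det A\,\det B,
\end{equation}
so the Kostka matrix is invertible as soon as sibling nodes carry different
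parameters \cite[Sections 3 and 4]{LNT}.

\subsection{Codes associated with a forest}

Start from a \emph{base code} $G_0=(g_j)_{j\in[n_0]}$ on a space $M_0$ of
dimension $k_0$, and take one tree of parameters $(y_{j,u})$ for each
$j\in[n_0]$, siblings being always different. Let $N_i=[n_0]\times\{0,1\}^i$ be
the set of nodes of depth $i$ in this forest. The children of a node $v$ are
written $v0$ and $v1$.

\begin{definition}
For $0\le i\le d$, the \emph{foldable code} $G_i$ is the family of the forms
\begin{equation}
g_v=g_j\otimes K(Y_{j,u}),\qquad v=(j,u)\in N_i,
\end{equation}
on $M_i=M_0\otimes\QSym_{i+1}$. Its length is $n_i=2^in_0$ and its rate is
$R=k_0/n_0$.
\end{definition}

Writing a message of $M_{i+1}$ as $l+r\xi_{i+1}$, we identify $M_{i+1}$ with
$M_i\oplus M_i$, and
\begin{equation}\label{rec}
g_{vs}(l,r)=g_v(l)+y_{vs}\,g_v(r)\qquad(v\in N_i,\ s\in\{0,1\}).
\end{equation}
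This is the recursion by which foldable codes are defined in \cite{ZCF}.

\subsection{Random parameters}

Fix one of the sets
\begin{equation}
\Omega=\{(y,y')\in\F^2: y\ne y'\}\qquad\text{or}\qquad
\Omega=\{(y,a-y): y\ne a-y\},
\end{equation}
where $a\in\F$, and $a\neq0$ in characteristic $2$. The choice made in
\cite{ZCF} for odd $q$ is the second one, with $a=0$. We need two properties.

\smallskip
($\Omega1$) The set $\Omega$ contains $(\alpha,\beta)$ and $(\beta,\alpha)$ for
some $\alpha\ne\beta$.

($\Omega2$) A polynomial of total degree at most $D$ which is not identically
zero on $\Omega$ vanishes on a proportion at most $D/(q-1)$ of $\Omega$.
\smallskip

For the second property, note that a nonzero polynomial has at most $Dq$ zeros
in the plane, and at most $D$ zeros on a line on which it does not vanish
identically.

In a \emph{random foldable code}, the pairs $(y_{v0},y_{v1})$ are independent
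and uniform in $\Omega$. We say that it has a \emph{random base} if, moreover,
the $g_j$ are uniform linear forms, independent of each other and of the pairs.

\subsection{The size of the field}

The elements $K^*(X)$ give codewords of small weight, whatever the parameters.

\begin{proposition}\label{prop-low}
Every foldable code satisfies $\delta(G_d)\le(1-1/q)^d\,\delta(G_0)$. In
particular, $\delta(G_d)\ge\delta>0$ with $\delta<1$ forces
$q\ge d/\ln(1/\delta)$.
\end{proposition}

\begin{proof}
Let $m\in M_0$ achieve $\delta(G_0)$. The message $m\otimes K^*(X)$ is nonzero,
and by \eqref{pairing} its coordinate $(j,u)$ is
$g_j(m)\prod_i(x_i-y_{j,u_1\dots u_i})$. For $X$ uniform in $\F^d$, the product
is nonzero with probability $(1-1/q)^d\le e^{-d/q}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Profiles and their generating function}

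\subsection{Profiles}

We describe configurations of a few codewords by the linear conditions which
they satisfy at each coordinate. This language, and the threshold \eqref{dens}
below, come from Levi, Mosheiff and Shagrithaya \cite{LMS}.

Fix $w\ge1$, the space $E=\F^w$, and a set $\V$ of at most $\tau$ subspaces of
$E$, with $0\in\V$.

\begin{definition}
A \emph{profile} for the code $G$ is a family $U=(U_j)\in\V^N$. It is
\emph{realizable} if the space
\begin{equation}
\Sol_G(U)=\{\varphi\in\Hom(E,M):\ g_j(\varphi(U_j))=0\text{ for all }j\}
\end{equation}
is nonzero. Its \emph{density} is
\begin{equation}\label{dens}
t(U)=\min_{E'\subsetneq E}\ \sum_{j\in N}\theta_{E'}(U_j),
\qquad\text{where}\quad
\theta_{E'}(V)=\frac{\dim\,(V+E')/E'}{\dim E/E'}.
\end{equation}
\end{definition}

For example, if $w=1$, a profile is a set of coordinates and its density is its
cardinality. It is realizable if the codeword of some nonzero message vanishes
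on it.

To \emph{erase} an entry of a profile is to replace it by $0$. This preserves
realizability, and it lowers the density by at most $1$, because
$0\le\theta_{E'}\le1$. For a real number $Q\ge1$, set
\begin{equation}
Z(G)=\sum_{U\text{ realizable}}Q^{t(U)}.
\end{equation}
The zero profile shows that $Z(G)\ge1$, and for $Q>1$ every realizable profile
satisfies
\begin{equation}\label{tZ}
t(U)\le\log_QZ(G).
\end{equation}
We shall prove that one step of \eqref{rec} does little more than square $Z$.

\subsection{Parameters with two values}

In this subsection and the next two, $G=(g_j)_{j\in[n]}$ is a fixed code, and
$G'$ is obtained from it by \eqref{rec}. Its coordinates are the $js$, for
$j\in[n]$ and $s\in\{0,1\}$. A profile $U$ for $G'$ is \emph{persistent} if it
is realizable for all values of the pairs $(y_{j0},y_{j1})$ in $\Omega$.

For a boolean word $\sigma\in\{0,1\}^n$, let $\bar\sigma$ be its complement, and
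let $U^\sigma=(U_{j\sigma_j})_{j\in[n]}$. Thus $\sigma$ splits $U$ into two
profiles $U^\sigma$ and $U^{\bar\sigma}$ for $G$. The next lemma is the
factorization \eqref{block}, stated for kernels.

\begin{lemma}\label{lem-split}
If $U$ is persistent, then for each $\sigma$, at least one of $U^\sigma$ and
$U^{\bar\sigma}$ is realizable.
\end{lemma}

\begin{proof}
By ($\Omega1$), we may take $y_{j\sigma_j}=\alpha$ and $y_{j\bar\sigma_j}=\beta$
for all $j$. Write $\varphi:E\to M\oplus M$ as $(l,r)$. By \eqref{rec},
$\varphi$ lies in $\Sol_{G'}(U)$ if and only if $l+\alpha r\in\Sol_G(U^\sigma)$
and $l+\beta r\in\Sol_G(U^{\bar\sigma})$. As $\alpha\ne\beta$, these two maps
vanish together only when $\varphi=0$.
\end{proof}

\subsection{Random parameters and erasures}

From now on $q\ge2w+1$, and $p=2w/(q-1)$. For $B\subseteq[n]$, let $U_B$ be
obtained from $U$ by erasing the entries $j0$ and $j1$ for all $j\in B$. The
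following comparison plays the role of the certificates of \cite{GZ,AGL}.

\begin{lemma}\label{lem-erase}
Let $B$ contain each $j\in[n]$ independently with probability $p$. For random
parameters, and for every profile $U$,
\begin{equation}
\PP(U\text{ is realizable})\le\PP(U_B\text{ is persistent}).
\end{equation}
\end{lemma}

\begin{proof}
Take $B$ independent of the parameters. For $0\le a\le n$, let
$B_a=\{j\in B:j>a\}$. Give the pairs of index $j\le a$ their random values, and
let $\Ev_a$ be the event that the pairs of index $j>a$ can be chosen in $\Omega$
so that $U_{B_a}$ is not realizable. Then $\Ev_0$ says that $U_B$ is not
persistent, and $\Ev_n$ that $U$ is not realizable. It is enough to prove that
$\PP(\Ev_{a-1})\le\PP(\Ev_a)$.

Condition on $B_a$ and on the pairs of index $j<a$. Now $\Ev_{a-1}$ depends only
on whether $a\in B$, and $\Ev_a$ only on the pair of index $a$. If $\Ev_{a-1}$
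holds for $a\in B$, then $\Ev_a$ is certain, since restoring entries cannot
create solutions. If $\Ev_{a-1}$ never holds, there is nothing to prove.

In the remaining case, $\Ev_{a-1}$ holds only for $a\notin B$, and has
probability $1-p$. For some values of the pairs of index $j\ge a$, the linear
system defining $\Sol_{G'}(U_{B_a})$ has a nonzero minor of order equal to the
number of unknowns. Keep these values for $j>a$. At most $2w$ equations involve
$(y_{a0},y_{a1})$, and their coefficients have degree at most $1$ in this pair.
The minor is therefore a polynomial of degree at most $2w$, not identically zero
on $\Omega$. By ($\Omega2$), $\Ev_a$ has probability at least $1-p$.
\end{proof}

\subsection{Counting persistent profiles}

Lemma~\ref{lem-split} only gives one realizable half. By moving from $\sigma$ to
$\bar\sigma$ one letter at a time, we can almost get two.

\begin{lemma}\label{lem-count}
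Let $h=n^{2/3}$. If $n$ is large enough in terms of $w$ and $\tau$, then
\begin{equation}
\sum_{U\text{ persistent}}Q^{t(U)}\le 4n\tau\,Q^{2h+1}\,Z(G)^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix a persistent $U$. For $\sigma\in\{0,1\}^n$ and $0\le a\le n$, let
$\sigma(a)$ be obtained by complementing the first $a$ letters of $\sigma$, and
put
\begin{equation}
X_a=U^{\sigma(a)},\qquad Y_a=U^{\overline{\sigma(a)}}.
\end{equation}
Call $\sigma$ \emph{even} if these $2(n+1)$ profiles all have density at least
$t(U)/2-h$.

If $\sigma$ is uniform, so are $\sigma(a)$ and its complement. For a given $E'$,
the sum of $\theta_{E'}$ over the entries of $X_a$, or of $Y_a$, has $n$
independent terms in $[0,1]$, and its mean is at least $t(U)/2$. By Hoeffding's
inequality, it is less than $t(U)/2-h$ with probability at most $e^{-2h^2/n}$.
The $\theta_{E'}$ define at most $w(w+1)^\tau$ functions on $\V$. Hence at least
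$2^{n-1}$ words are even, provided that
\begin{equation}
2(n+1)\,w(w+1)^\tau e^{-2n^{1/3}}\le\tfrac12 .
\end{equation}

Let $\sigma$ be even. By Lemma~\ref{lem-split}, one of $X_a,Y_a$ is realizable
for each $a$. Suppose that $X_0$ is, and let $j\in[n]$ be maximal such that
$X_0,\dots,X_{j-1}$ are realizable. If $j<n$, then $X_j$ is not realizable, so
$Y_j$ is. If $j=n$, then $Y_j=X_0$ is realizable as well. Now $Y_j$ and
$Y_{j-1}$ differ only in their $j$th entry. So, with $\rho=\sigma(j-1)$,

\smallskip
(i) $U^\rho$ is realizable,

(ii) $U^{\bar\rho}$ becomes realizable when its $j$th entry is erased,

(iii) $t(U)\le t(U^\rho)+t(U^{\bar\rho})+2h$.
\smallskip

If $X_0$ is not realizable, we exchange $X$ and $Y$, and get the same conclusion
with $\rho=\overline{\sigma(j-1)}$. A pair $(\rho,j)$ arises from at most two
words $\sigma$. Thus at least $2^{n-2}$ pairs $(\rho,j)$ satisfy (i)--(iii), and
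\begin{equation}
2^{n-2}\,Q^{t(U)}\le Q^{2h}\sum_{(\rho,j)\text{ with (i), (ii)}}
Q^{t(U^\rho)}\,Q^{t(U^{\bar\rho})}.
\end{equation}

We sum this over $U$. For fixed $(\rho,j)$, the map
$U\mapsto(U^\rho,U^{\bar\rho})$ is a bijection onto the pairs of profiles for
$G$. The profiles satisfying (i) have total weight $Z(G)$. Those satisfying (ii)
have total weight at most $\tau QZ(G)$, since the erased entry has at most
$\tau$ values and adds at most $1$ to the density. There are $n2^n$ pairs
$(\rho,j)$, whence the result.
\end{proof}

\begin{proposition}\label{prop-step}
Under the same assumption on $n$, for random parameters,
\begin{equation}
\EE\,Z(G')\le(1+p\tau^2Q^2)^n\cdot4n\tau\,Q^{2h+1}\,Z(G)^2.
\end{equation}
\end{proposition}

\begin{proof}
In Lemma~\ref{lem-erase}, a given set $B$ has probability at most $p^{|B|}$. A
given profile $U'$ equals $U_B$ for at most $\tau^{2|B|}$ profiles $U$, and then
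$t(U)\le t(U')+2|B|$. Hence
\begin{equation}
\EE\,Z(G')\le\sum_{B\subseteq[n]}(p\tau^2Q^2)^{|B|}
\sum_{U'\text{ persistent}}Q^{t(U')},
\end{equation}
and Lemma~\ref{lem-count} applies.
\end{proof}

\subsection{The whole forest}

We can now bound the densities at all levels at once.

\begin{theorem}\label{thm-main}
Let $n_0$ be large enough in terms of $w$ and $\tau$, let $q\ge2w+1$ and
$3\le Q\le q$. Consider a random foldable code with a random base. With
probability at least $1-3Q^{-n_0^{2/3}}$, for all $i\le d$, every realizable
profile $U\in\V^{N_i}$ for $G_i$ satisfies
\begin{equation}\label{mainbound}
\frac{t(U)}{n_i}\le R+\frac{\ln\tau}{\ln Q}+\frac{12}{n_0^{1/3}}
+\frac{d\,w\tau^2Q^2}{q-1}.
\end{equation}
If $w=1$, the same is true for any fixed MDS base code.
\end{theorem}

\begin{proof}
Let $z_i=n_i^{-1}\log_QZ(G_i)$ and $h_i=n_i^{2/3}$. By \eqref{tZ}, it suffices to
bound $z_i$.

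Consider first a random base, and a profile $U$ of density $t$. There are at
most $q^{e(k_0+w)}$ maps $\varphi:E\to M_0$ of rank $e\ge1$. If $E'$ is the
kernel of such a map, $g_j$ vanishes on $\varphi(U_j)$ with probability
$q^{-e\theta_{E'}(U_j)}$. So $\varphi$ is a solution with probability at most
$q^{-et}$. For $t\ge k_0+w+1$, this gives
\begin{equation}
\PP(U\text{ is realizable})\le\sum_{e\ge1}q^{-e(t-k_0-w)}
\le q^{k_0+w+1-t}\le Q^{k_0+w+1-t},
\end{equation}
and the last bound is trivial for smaller $t$. Therefore
$\EE\,Z(G_0)\le\tau^{n_0}Q^{k_0+w+1}$. We may assume $w+1\le h_0$. By Markov's
inequality, except with probability $Q^{-h_0}$,
\begin{equation}\label{z0}
z_0\le R+\frac{\ln\tau}{\ln Q}+2n_0^{-1/3}.
\end{equation}
For $w=1$ and an MDS base, realizable profiles have density less than $k_0$, so
that \eqref{z0} always holds.

Next, condition on $G_i$. By Proposition~\ref{prop-step} and Markov's
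inequality, except with probability $Q^{-h_i}$,
\begin{equation}
\log_QZ(G_{i+1})\le2\log_QZ(G_i)+3h_i+1+\ln(4n_i\tau)+n_ip\tau^2Q^2,
\end{equation}
where we used $\ln Q\ge1$. For $n_0$ large, $1+\ln(4n_i\tau)\le h_i$. Dividing by
$2n_i$, we get
\begin{equation}
z_{i+1}\le z_i+2n_i^{-1/3}+\frac{w\tau^2Q^2}{q-1}.
\end{equation}
Since $\sum_in_i^{-1/3}\le5n_0^{-1/3}$, this proves \eqref{mainbound}. Finally,
$h_i\ge h_0+i$ for $n_0\ge3$, so the exceptional probabilities add up to at most
$3Q^{-h_0}$.
\end{proof}

Note that the depth $d$ occurs in \eqref{mainbound} only through $d/(q-1)$. The
cost $\ln\tau/\ln Q$ of counting the profiles is paid once, at the base.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Distance and lists}

\subsection{The minimum distance}

The specialization $w=1$ covers the codes of \cite{ZCF} with any MDS base,
however short.

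\begin{theorem}\label{thm-dist}
For all $n_0\ge1$ and $\eps,\kappa\in(0,1)$, there is a constant $A$ with the
following property. If $G_0$ is an MDS code of length $n_0$, $d\ge1$ and
$q\ge Ad$, then $\delta(G_d)\ge1-R-\eps$ with probability at least $1-\kappa$.
\end{theorem}

\begin{proof}
Let $w=1$, $\tau=2$ and $Q=2^{3/\eps}$. Choose $b$ such that $n_b$ is large
enough to be the base length in Theorem~\ref{thm-main}, with
$12n_b^{-1/3}\le\eps/3$ and $3Q^{-n_b^{2/3}}\le\kappa/2$.

Suppose that $G_i$ is MDS, with $k=\dim M_i$, and let $U$ be a set of $2k$
coordinates of $G_{i+1}$. The number of sibling pairs meeting $U$ exactly once
is even. Hence some $\sigma$ splits $U$ into two sets of size $k$, and by
Lemma~\ref{lem-split}, $U$ is not persistent. By Lemma~\ref{lem-erase}, it is
realizable with probability at most $\PP(B\neq\emptyset)\le n_ip$. So $G_{i+1}$
fails to be MDS with probability at most $4^{n_i}\cdot2n_i/(q-1)$.

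If $A$ is large, $G_{\min(b,d)}$ is therefore MDS with probability at least
$1-\kappa/2$. This settles the case $d\le b$. For $d>b$, apply
Theorem~\ref{thm-main} with base $G_b$. The last term of \eqref{mainbound} is at
most $\eps/3$ for large $A$, so no nonzero message has more than $(R+\eps)n_d$
zeros.
\end{proof}

\subsection{The generalized Singleton bound}

Up to rounding, no code of rate $R$ over a large alphabet has lists of size $L$
beyond the relative radius $\frac{L}{L+1}(1-R)$ \cite{ST}. Random foldable codes
come within $\eps$ of this bound, even for the average radius.

\begin{theorem}\label{thm-list}
Let $\eps\in(0,1)$ and $L\ge1$. Let $n_0$ be large enough in terms of $\eps$ and
$L$, let $d\ge1$, and let
\begin{equation}
q\ge2^{10(L+1)/\eps}\,d.
\end{equation}
With probability at least $1-2^{-n_0^{2/3}}$, the random foldable code with a
random base has the following property. For all $i\le d$, all words
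$f\in\F^{N_i}$, and all sets $I\subseteq M_i$ with $2\le|I|\le L+1$,
\begin{equation}\label{list}
\sum_{m\in I}\agr(G_i(m),f)\le n_i+(|I|-1)(R+\eps)\,n_i.
\end{equation}
\end{theorem}

\begin{proof}
For $1\le w\le L$, identify $E$ with the space of vectors of sum zero in
$\F^{w+1}$. For $S\subseteq[w+1]$, let $E_S$ consist of those supported by $S$,
and let $\V$ be the set of all the $E_S$. Take $\tau=2^{L+1}$ and
$Q=\tau^{3/\eps}$. With $x=(L+1)/\eps\ge2$, we have $3L/\eps\le3x\le2^{2x}/2$,
$\tau^2\le2^{2x}$ and $Q^2=2^{6x}$. So each of the three error terms of
\eqref{mainbound} is at most $\eps/3$. Except with probability
$3LQ^{-n_0^{2/3}}\le2^{-n_0^{2/3}}$, all realizable profiles, for all $w\le L$
and $i\le d$, have density at most $t=(R+\eps)n_i$.

Suppose now that \eqref{list} fails. Let $S_j=\{m\in I:g_j(m)=f_j\}$ for
$j\in N_i$, and for $J\subseteq I$, put
\begin{equation}
e(J)=\sum_j(|S_j\cap J|-1)_+.
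\end{equation}
Then $e(I)>t(|I|-1)$. Choose a minimal nonempty $J$ with $e(J)>t(|J|-1)$. It has
$w+1$ elements for some $w\in[L]$, and we use them to index the coordinates of
$\F^{w+1}$. The map $\varphi(x)=\sum_{m\in J}x_m\,m$ is nonzero on $E$, and is a
solution for the profile $U_j=E_{S_j\cap J}$. We show that $t(U)>t$, by the
partition argument of Chen and Zhang \cite{CZ}.

Let $E'\subsetneq E$ have codimension $c$. The images of the $w+1$ unit vectors
in $\F^{w+1}/E'$ span an affine space of dimension $c$. Choose $c+1$ of them
which are affinely independent, and let $A_0\subset\dots\subset A_c$ be the
affine spaces spanned by the first $1,\dots,c+1$ of these. Let $J_a$ be the set
of the $m\in J$ whose unit vector is sent into $A_a\setminus A_{a-1}$, where
$A_{-1}=\emptyset$. The $J_a$ form a partition of $J$ into $c+1\ge2$ nonempty
blocks, and points taken from different blocks are affinely independent. If
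$S_j$ meets $b_j$ blocks, it follows that
\begin{equation}
\dim\,(U_j+E')/E'\ge(b_j-1)_+
=(|S_j\cap J|-1)_+-\sum_a(|S_j\cap J_a|-1)_+.
\end{equation}
We sum over $j$. By the minimality of $J$, the result is at least
\begin{equation}
e(J)-\sum_ae(J_a)>t(|J|-1)-t\sum_a(|J_a|-1)=tc.
\end{equation}
Thus $t(U)>t$, a contradiction.
\end{proof}

For example, with $L=\lceil1/\eps\rceil$, a ball of relative radius $1-R-2\eps$
contains at most $L$ codewords.

\begin{note}
The case $|I|=2$ of \eqref{list} says that $\delta(G_d)\ge1-R-\eps$. By
Proposition~\ref{prop-low}, the factor $d=\log_2(n_d/n_0)$ in the field size
cannot be improved, either here or in Theorem~\ref{thm-dist}. Some assumption on
the base is also necessary. Indeed, $G_d$ contains the code $G_0$ with each
coordinate repeated $2^d$ times, and so inherits its large lists.
\end{note}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
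\section{Correlated agreement}

In this section, we fix $\eps\in(0,1)$ and set
\begin{equation}
r=\lceil4/\eps\rceil,\qquad m=\lceil4r/\eps\rceil,\qquad T=R+\eps/2.
\end{equation}
We assume that the base is random, that $n_0$ is large enough in terms of
$\eps$, and that $q\ge n_d$.

\subsection{Subcodes}

Over such a field, we can afford to treat all the sets $\V$ together. The result
is a form of the subspace design property used in \cite{CZ,GG}, restricted to
families with boundedly many distinct members.

\begin{proposition}\label{prop-design}
With probability at least $1-q^{-\sqrt{n_0}}$, the following holds for all
$i\le d$. Let $W$ be a subspace of $C(G_i)$ of dimension at most $r$. For
$j\in N_i$, let $W_j$ be a subspace of $W$ whose words vanish at $j$. If at most
$2^m$ of the $W_j$ are distinct, then
\begin{equation}\label{design}
\sum_j\dim W_j\le Tn_i\dim W.
\end{equation}
\end{proposition}

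\begin{proof}
Apply Theorem~\ref{thm-main} with $\tau=2^m+1$ and $Q=q^{1/4}$, to all $w\le r$
and all $\V$. Since $q\ge2^dn_0$ and $d\,2^{-d/2}\le2$, the error terms of
\eqref{mainbound} add up to at most
\begin{equation}
\frac{4\ln\tau}{\ln n_0}+\frac{12}{n_0^{1/3}}+\frac{4r\tau^2}{n_0^{1/2}}
\le\frac\eps2 .
\end{equation}
There are at most $rq^{r^2\tau}$ pairs $(w,\V)$, and
$3rq^{r^2\tau}Q^{-n_0^{2/3}}\le q^{-\sqrt{n_0}}$. Outside an event of at most
this probability, all the realizable profiles in question have density at most
$Tn_i$.

If \eqref{design} fails, choose a minimal subspace $E\subseteq W$ such that
$\sum_j\dim(W_j\cap E)>Tn_i\dim E$. It is nonzero. Let $U_j=W_j\cap E$. For
$E'\subsetneq E$, minimality gives
\begin{equation}
\sum_j\dim\,(U_j+E')/E'=\sum_j\dim(W_j\cap E)-\sum_j\dim(W_j\cap E')
>Tn_i\dim E/E'.
\end{equation}
So $U$ has density greater than $Tn_i$. But it is realizable, since any linear
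lifting of $E$ to the messages is a solution.
\end{proof}

\subsection{Lines of words}

Let $G$ be a code of length $n$ and rate $R$, and let $f,f'$ be two words. A
scalar $\lambda\in\F$ is \emph{exceptional} for $(f,f')$ if, on some set of at
least $(R+\eps)n$ coordinates, $f+\lambda f'$ coincides with a codeword and $f'$
coincides with none. A bound on the proportion of exceptional scalars is called
\emph{mutual correlated agreement} in \cite{WHIR}. As in \cite{GG}, we obtain
one by showing that many nearby codewords would have to lie on a line.

\begin{theorem}\label{thm-mca}
With probability at least $1-q^{-\sqrt{n_0}}$, for all $i\le d$, every pair of
words has at most $21n_i/\eps^2$ exceptional scalars with respect to $G_i$.
\end{theorem}

\begin{proof}
Assume the conclusion of Proposition~\ref{prop-design}, and write $n=n_i$ and
$C=C(G_i)$. Let $\Lambda$ be the set of exceptional scalars for $(f,f')$. For
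$\lambda\in\Lambda$, choose a set $A_\lambda$ of coordinates and a codeword
$c_\lambda$ as in the definition, and put
\begin{equation}
P_\lambda=(1,\lambda,c_\lambda)\in\F^2\oplus C,\qquad
S_j=\{\lambda\in\Lambda:j\in A_\lambda\}.
\end{equation}
For $S\subseteq\Lambda$, let $\<S\>$ be the span of the $P_\lambda$ for
$\lambda\in S$. Let $W(S)=\<S\>\cap C$ and $\nu(S)=\dim W(S)$, so that
$\nu(S)=(\dim\<S\>-2)_+$. If $S\subseteq S_j$, the words of $W(S)$ vanish at
$j$, because the form $(x,x',c)\mapsto c_j-xf_j-x'f'_j$ vanishes on $\<S\>$.

First, $\nu(S)=0$ implies $|S|\le n$. Indeed, there are then $c,c'\in C$ such
that $c_\lambda=c+\lambda c'$ for $\lambda\in S$. Each $A_\lambda$ contains a
coordinate $j$ with $f'_j\ne c'_j$, and the equation
$f_j+\lambda f'_j=c_j+\lambda c'_j$ determines $\lambda$ from $j$.

Next, $\dim\<\Lambda\><r$. Otherwise, take $J\subseteq\Lambda$ indexing $r$
independent vectors, and apply \eqref{design} to $W(J)$ and the $W(S_j\cap J)$.
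This gives
\begin{equation}
(R+\eps)nr-2n\le\sum_j\nu(S_j\cap J)\le Tn(r-2),
\end{equation}
whence $r<4/\eps$, which is false.

We may assume that $|\Lambda|>n$, so that $\nu(\Lambda)\ge1$. Among the subsets
with $\nu\ge1$, let $\Gamma$ maximize $\gamma=(|\Gamma|-n)/\nu(\Gamma)$. Then
$\gamma>0$, and
\begin{equation}\label{gamma}
|S|\le n+\gamma\,\nu(S)\qquad\text{for all }S\subseteq\Lambda.
\end{equation}
To apply \eqref{design} to $W(\Gamma)$, we reduce the number of distinct
subspaces by the sampling argument of \cite{GW}. Draw
$\lambda_1,\dots,\lambda_{m+1}$ independently and uniformly in $\Gamma$, let
$J=\{\lambda_1,\dots,\lambda_m\}$, and put
\begin{equation}
S'_j=\{\lambda\in S_j\cap\Gamma:\ P_\lambda\in\<S_j\cap J\>\}.
\end{equation}
For a given $j$, consider the indices $a\le m+1$ such that $\lambda_a\in S_j$
and $P_{\lambda_a}$ is outside the span of the $P_{\lambda_b}$ with $b\ne a$ and
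$\lambda_b\in S_j$. The corresponding vectors are independent, so there are at
most $r$ such indices. By symmetry, $m+1$ is one of them with probability at
most $r/(m+1)\le\eps/4$. This means that
$\EE\,|(S_j\cap\Gamma)\setminus S'_j|\le\eps|\Gamma|/4$. Hence, for some $J$,
\begin{equation}
\sum_j|S'_j|\ge(R+3\eps/4)\,n\,|\Gamma|.
\end{equation}
On the other hand, the spaces $W(S'_j)=W(S_j\cap J)$ take at most $2^m$ values.
By \eqref{gamma} and \eqref{design},
\begin{equation}
\sum_j|S'_j|\le n^2+\gamma\,Tn\,\nu(\Gamma)\le n^2+(R+\eps/2)\,n\,|\Gamma|.
\end{equation}
Therefore $\gamma\le|\Gamma|\le4n/\eps$. Since $r\le5/\eps$, \eqref{gamma} gives
$|\Lambda|\le n+\gamma r\le21n/\eps^2$.
\end{proof}

\subsection{The folding test}

Siblings having different parameters, each word $f\in\F^{N_{i+1}}$ can be
written in a unique way as
\begin{equation}
f(vs)=f^0(v)+y_{vs}f^1(v),\qquad f^0,f^1\in\F^{N_i}.
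\end{equation}
By \eqref{rec}, $f$ is a codeword if and only if $f^0$ and $f^1$ are.

The test of \cite{FRI,ZCF} for a word $f_d\in\F^{N_d}$ runs as follows. For
$i=d-1,\dots,0$, the verifier draws $\lambda_i$ uniformly in $\F$, and then the
prover commits to a word $f_i\in\F^{N_i}$. The verifier checks that $f_0$ is a
codeword. It then makes $\ell$ independent \emph{queries}. A query picks a
uniform node of $N_{d-1}$, and checks that
\begin{equation}\label{check}
f_i(v)=f_{i+1}^0(v)+\lambda_if_{i+1}^1(v)
\end{equation}
at this node and at all its ancestors, $i$ being the depth of $v$. If $f_d$ is a
codeword, an honest prover always succeeds.

The passage from mutual correlated agreement to soundness is known (see
\cite{GMW}). We include it, as it is short.

\begin{corollary}\label{cor-test}
Suppose that the code satisfies the conclusion of Theorem~\ref{thm-mca}, and
that $f_d$ is at relative distance $\delta$ from $C(G_d)$. Against any prover,
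the verifier accepts with probability at most
\begin{equation}
\frac{21\,n_d}{\eps^2q}+\max(1-\delta,\ R+\eps)^\ell .
\end{equation}
\end{corollary}

\begin{proof}
The word $f_{i+1}$ is fixed before $\lambda_i$ is drawn, and
$\sum_{i<d}n_i<n_d$. So the first term bounds the probability that some
$\lambda_i$ is exceptional for $(f^0_{i+1},f^1_{i+1})$. Suppose that none is,
and that $f_0$ is a codeword.

Let $A_i\subseteq N_i$ be the set of the nodes $v$ such that \eqref{check} holds
at $v$ and at all its ancestors. A query succeeds with probability
$a=|A_{d-1}|/n_{d-1}$. Since $A_{i+1}$ consists of children of nodes of $A_i$,
we have $|A_i|\ge an_i$ for all $i$.

Assume $a\ge R+\eps$. Suppose that $f_i$ coincides with a codeword on $A_i$, as
is the case for $i=0$. By \eqref{check}, and since $\lambda_i$ is not
exceptional, so do $f^1_{i+1}$ and $f^0_{i+1}$. By \eqref{rec}, $f_{i+1}$
coincides with a codeword on all the children of the nodes of $A_i$. By
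induction, $f_d$ coincides with a codeword on $an_d$ coordinates, so that
$a\le1-\delta$.
\end{proof}

The constant $R$ cannot be lowered. Choose $k_0$ independent forms $g_j$ in the
base. Since the Kostka matrices are invertible, the leaves of the corresponding
$k_0$ trees carry a basis of the linear forms on $M_d$. Any word $f_d$ therefore
coincides with some codeword on these leaves, and a prover who folds this
codeword passes each query with probability at least $k_0/n_0=R$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
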